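\documentclass[10pt]{article}
\usepackage{fullpage,times,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent\textbf{Proof:}}{\hfill$\blacksquare$\medskip}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ketbra}[2]{|#1\rangle\!\langle#2|}
\newcommand{\E}{\mathrm{e}}
\newcommand{\Ex}{\mathbb{E}}

\title{How Far Does Adiabatic Quantum Computation Get on Random $k$-SAT?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}\\
We prove that the quantum adiabatic algorithm, under every monotone schedule, needs exponential time on random $k$-SAT above a clause density of order $2^k/k$. For large $k$ this includes densities at which a classical algorithm finds solutions in polynomial time.

\section{Introduction}
The quantum adiabatic algorithm of Farhi et al.~\cite{farhi00} minimizes a function $f$ by gradually replacing a transverse field with a Hamiltonian whose energies are the values of $f$. Much of the interest in it came from simulations on small \emph{random} instances of an NP-complete problem~\cite{farhi01}. The algorithm is now known to beat every classical method on certain black-box functions~\cite{lwwz,zheng}. Its behavior on large random instances has been harder to settle.

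Van Dam, Mosca and Vazirani~\cite{dmv} showed that the algorithm can fail on an easy problem. They perturbed the Hamming weight so that its minimum lies in a narrow basin, and proved that the spectral gap becomes exponentially small. Such gaps were later proved for specially designed local problems~\cite{dv,reichardt}, most recently for independent sets in graphs of bounded degree~\cite{zww}. These results concern constructed instances, and a small gap does not by itself exclude a fast run that leaves the ground state and returns to it. Direct bounds on the running time are known when the initial Hamiltonian is a projector or the values of $f$ are scrambled~\cite{fail}. For random formulas, exponential slowdown has been predicted by approximate and numerical methods~\cite{skm,jorg,akr} (see~\cite{ks} for a criticism of the last of these). The rigorous limits that we know of for sparse random instances stop at logarithmic time or circuit depth~\cite{fgg,mkb,chm}. This article answers three questions that this work leaves open.

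Does the algorithm take exponential time on random formulas? We prove that it does for random $k$-SAT with $n$ variables and $m$ clauses, at every fixed density $m/n\geq 1600\cdot 2^k/k$. For large $k$ this covers all but an $O(1/k)$ fraction of the satisfiable range. A run of duration $T$ finds a solution with probability at most $(1+T)\E^{-cn}$. The bound comes from the Schr\"odinger equation itself, and holds for every monotone schedule, even one chosen with full knowledge of the formula. We also prove that the gap is exponentially small. To our knowledge, neither statement has been proved before.

Is this only because the formulas are hard for every algorithm? It is not. Coja-Oghlan's classical algorithm~\cite{fix} succeeds in polynomial time up to density about $2^k\ln k/k$, which is also where the solution space is known to shatter~\cite{aco}. Hence, as $k$ grows, the adiabatic algorithm stalls at a density lower than the classical one by a factor $\Omega(\ln k)$.

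Can the algorithm at least find good approximate solutions? At density $\nu 2^k/k$ we show that, in subexponential time, it removes at most a fraction $39/\sqrt{\nu}$ of the violations of a random assignment. For 3SAT we give explicit satisfiable formulas, with a bounded number of occurrences per variable, on which it needs exponential time to beat the trivial fraction $7/8$ by any prescribed constant.

All these results follow from one theorem about functions whose low-cost strings have few downhill neighbors. While the field is strong, such strings form an energy barrier that the state cannot cross. When the field is weak enough for the barrier to disappear, too little of it remains to carry away much energy. This picture of a metastable state goes back to the analysis of fully connected ferromagnets by Bapst and Semerjian~\cite{bs}. Extensive barriers have been used to prove localization in the wells of classical codes, for static~\cite{ynl} and for time-dependent~\cite{yuwei} perturbations. Here the barrier is created by the transverse field, and we must control the state along the entire path, where neither Hamiltonian is a small perturbation of the other.

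\section{Adiabatic Optimization with an Arbitrary Schedule}
For $z\in\{0,1\}^n$, let $z^i$ be $z$ with bit $i$ flipped, and let $X_i\ket{z}=\ket{z^i}$. Given $f:\{0,1\}^n\to\mathbb{R}$, we use the same Hamiltonians as the lower bound of~\cite{dmv}:
\[
H_0:=\sum_{i=1}^n N_i,\quad N_i:=\frac{1-X_i}{2},\qquad
H_f:=\sum_z f(z)\ketbra{z}{z},\qquad
H(s):=(1-s)H_0+sH_f .
\]
We have $0\leq H_0\leq n$, and the ground state of $H_0$ is the uniform superposition $\ket{\hat 0^n}$. The gap between the two lowest eigenvalues of $H(s)$ is $g(s)$. We write $\bar f$ for the average of $f$, and $V$ for both the function $f-\bar f$ and the operator $H_f-\bar f$. Inequalities between operators refer to the positive semidefinite order.

A \emph{schedule} of duration $T$ is any nondecreasing function $s:[0,T]\to[0,1]$, so pauses and jumps are allowed. The algorithm starts in $\ket{\psi(0)}=\ket{\hat 0^n}$, evolves by $\mathrm{i}\frac{d}{dt}\ket{\psi(t)}=H(s(t))\ket{\psi(t)}$, and outputs the result of measuring $\psi(T)$ in the computational basis. Replacing $s$ by $\lfloor js\rfloor/j$ moves $\psi(T)$ by at most $T\|H_f-H_0\|/j$. Our bounds will not depend on $j$, so we may assume that the schedule consists of finitely many \emph{stages}, on each of which $s$ is constant.

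We consider functions $f=f_1+\dots+f_m$, where $f_a$ takes values in $[0,1]$ and depends only on a nonempty set of bits, its support. Let $d_i$ be the number of these supports that contain $i$, so that $|V(z)-V(z^i)|\leq d_i$. Two properties of $f$ will matter.

The first replaces bounded degree, which random formulas do not have. The \emph{terms} are the $m$ diagonal operators $f_a$ and the $n$ operators $N_i$, the latter with support $\{i\}$. A \emph{chain} of length $r$ is a sequence of terms $(h_0,\dots,h_r)$, with repetitions allowed, in which the support of each $h_j$ with $j\geq1$ meets the support of an earlier term. Let $C_r$ be the number of such chains. For $L\geq 1$, we call $f$ \emph{$L$-sparse} if
\[
C_r\leq n\,r!\,L^{r+1}\qquad\text{for all } r\geq 0 .
\]
The term $N_i$ followed by any $r$ of the $f_a$ that involve bit $i$ is a chain, and so
\begin{equation}\label{eq:deg}
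\sum_i d_i^{\,r}\leq n\,r!\,L^{r+1}.
\end{equation}

The second property concerns the landscape. For $\eta>0$ and $0<\kappa<\frac12$, we call $f$ \emph{$(\eta,\kappa)$-steep} if every $z$ with $V(z)\leq-\eta n$ has at most $\kappa n$ indices $i$ with $f(z^i)\leq f(z)$.

\section{Tracking the Energy}\label{sec:energy}
Under a monotone schedule, the suitably rescaled mean energy cannot increase~\cite{callison}. We need a version of this fact with exponentially small tails. The matrix exponential is not operator monotone, but for sparse functions it nearly is. We show this by the commutator expansion familiar from~\cite{akl}. Related tail bounds for driven local Hamiltonians appear in~\cite{yuwei}.

In this section $f$ is $L$-sparse, and we fix constants
\begin{equation}\label{eq:const}
0<\varepsilon\leq 1,\qquad R\geq\max\Big\{1,\frac{L^3}{2\varepsilon}\Big\},\qquad
\theta:=\frac{\varepsilon}{4R^2L^2}.
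\end{equation}

\begin{lemma}\label{lem:field}
$\pm V\leq RH_0+\varepsilon n$.
\end{lemma}
\begin{proof}
Take a unit vector $\phi$, and put $p_i:=\bra{\phi}N_i\ket{\phi}$. The reduced state of $\phi$ on a set $S$ of qubits has weight at least $1-\sum_{i\in S}p_i$ on the uniform superposition. Its trace distance from that state is therefore at most $(\sum_{i\in S}p_i)^{1/2}\leq\sum_{i\in S}\sqrt{p_i}$. Applying this to the support of each $f_a$, and then using Equation~\ref{eq:deg}, we get
\[
|\bra{\phi}V\ket{\phi}|\leq\sum_i d_i\sqrt{p_i}
\leq\sum_i\Big(Rp_i+\frac{d_i^2}{4R}\Big)
\leq R\bra{\phi}H_0\ket{\phi}+\frac{L^3n}{2R}.
\]
The last term is at most $\varepsilon n$.
\end{proof}

\begin{lemma}\label{lem:mono}
Let $A$ and $B$ each have the form $aH_0+bV$ with $a,b\in[-R,R]$, and suppose that $B-A\leq wn$ with $w\geq0$. Put $A_u:=(1-u)A+uB$. Then the operator $\E^{-\theta(w+\varepsilon)un}\,\E^{\theta A_u}$ is nonincreasing in $u\in[0,1]$.
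\end{lemma}
\begin{proof}
Let $W:=B-A$. By Duhamel's formula,
\[
\frac{d}{du}\E^{\theta A_u}=\theta\,\E^{\theta A_u/2}\,\widetilde W\,\E^{\theta A_u/2},
\qquad
\widetilde W:=\int_{-1/2}^{1/2}\E^{x\theta A_u}\,W\,\E^{-x\theta A_u}\,dx ,
\]
and $\widetilde W$ is Hermitian. Up to multiples of the identity, $A_u$ and $W$ are combinations of terms with coefficients of size at most $R$ and $2R$, respectively. A nested commutator $[h_r,\dots,[h_1,h_0]\cdots]$ of terms has norm at most $2^r$, and it vanishes unless $(h_0,\dots,h_r)$ is a chain. For $r\geq1$, the $r$-fold commutator $[A_u,\dots,[A_u,W]\cdots]$ thus has norm at most $(2R)^{r+1}C_r$. Expanding the integrand in these commutators and using $\theta RL\leq\frac14$ gives
\[
\|\widetilde W-W\|\leq\sum_{r\geq1}\frac{(\theta/2)^r}{r!}(2R)^{r+1}C_r
\leq 2RLn\sum_{r\geq1}(\theta RL)^r\leq4\theta R^2L^2n=\varepsilon n .
\]
Hence $\widetilde W\leq(w+\varepsilon)n$, and so $\frac{d}{du}\E^{\theta A_u}\leq\theta(w+\varepsilon)n\,\E^{\theta A_u}$.
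\end{proof}

We use this lemma as follows. Let a vector $\chi$ evolve to $\chi'$ in finitely many stages (possibly none). Suppose that the Hamiltonian of stage $j$ commutes with $A_{u_j}$, where $0\leq u_1\leq u_2\leq\dots\leq u\leq 1$. The expectation of the operator in Lemma~\ref{lem:mono} is conserved during each stage, and it does not increase when we pass to a larger parameter. Therefore, however long the stages last,
\begin{equation}\label{eq:sweep}
\bra{\chi'}\E^{\theta A_u}\ket{\chi'}\leq\E^{\theta(w+\varepsilon)n}\,\bra{\chi}\E^{\theta A}\ket{\chi}.
\end{equation}

\section{A Lower Bound for Steep Functions}
This section proves the general result. It says that in subexponential time the algorithm gets below the average cost by at most a constant multiple of the depth at which steepness sets in.

\begin{theorem}\label{thm:general}
Fix $L$, $\eta$ and $\kappa$, put $\delta:=\frac12-\sqrt{\kappa(1-\kappa)}$, and fix $\Delta>\eta(1+1/\delta)$. There are $c>0$, $s_*<1$ and $n_0$ such that the following holds for every $L$-sparse, $(\eta,\kappa)$-steep function $f$ on $n\geq n_0$ bits.
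\begin{enumerate}
\item[(a)] For every $T$ and every schedule of duration $T$, the output $z$ satisfies $f(z)\leq\bar f-\Delta n$ with probability at most $(1+T)\E^{-cn}$.
\item[(b)] If $\min f\leq\bar f-\Delta n$, then $g(s)\leq\E^{-cn}$ for some $s\leq s_*$.
\end{enumerate}
\end{theorem}
Because $s_*<1$ is a constant, part (b) is not an artifact of a degenerate minimum of $f$.

For the proof, choose $0<\varepsilon\leq\min\{1,\eta/2\}$ so small that
\[
\Gamma:=\frac{\eta+10\varepsilon}{\delta}\qquad\text{satisfies}\qquad\eta+\Gamma+4\varepsilon\leq\Delta .
\]
Choose $R$ and $\theta$ as in Equation~\ref{eq:const}, with also $R\geq\Gamma$. Put $s_*:=1/(1+\Gamma)$ and $q:=\E^{-\theta\varepsilon n}$. We rescale the path by
\[
K(u):=(1-u)RH_0+uV,\qquad u(s):=\frac{sR}{1-s+sR}.
\]
The function $u(s)$ is increasing, and $H(s)-s\bar f$ is a positive multiple of $K(u(s))$. The value $u_*:=u(s_*)=R/(R+\Gamma)$ satisfies $u_*\geq\frac12$ and $(1-u_*)R=u_*\Gamma$.

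\subsection{The Barrier}
Steepness forces a state that lives on low-cost strings to have a large field energy. The proof is the bound on the spectral radius of an oriented graph that was used by Hayes~\cite{hayes}.

\begin{lemma}\label{lem:steep}
If $\phi$ is supported on strings with $V(z)\leq-\eta n$, then $\bra{\phi}H_0\ket{\phi}\geq\delta n\|\phi\|^2$.
\end{lemma}
\begin{proof}
Orient each hypercube edge between two such strings toward an endpoint with the smaller value of $f$, breaking ties arbitrarily. Every string then has at most $\kappa n$ outgoing edges, and at most $n$ edges in all. With $\tau:=\sqrt{(1-\kappa)/\kappa}>1$,
\[
\bra{\phi}\sum_iX_i\ket{\phi}
\leq\sum_{z\to z'}\Big(\tau|\phi(z)|^2+\frac{|\phi(z')|^2}{\tau}\Big)
\leq\Big(\kappa\tau+\frac{1-\kappa}{\tau}\Big)n\|\phi\|^2=(1-2\delta)n\|\phi\|^2 .
\]
The claim follows from $H_0=\frac12(n-\sum_iX_i)$.
\end{proof}

We now cut the hypercube in two. Let $P$ project onto the strings with $V(z)<-(\eta+\varepsilon)n$, and let $Q$ project onto the strings, on either side, that have a neighbor across this cut. Only these strings enter the commutator of $H(s)$ with $P$:
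\begin{equation}\label{eq:comm}
[H(s),P]=Q\,[H(s),P]\,Q,\qquad
\|[H(s),P]\|\leq\big\|[H_0-\tfrac n2,P-\tfrac12]\big\|\leq\tfrac n2 .
\end{equation}
Let $\Pi_u$ project onto the eigenvectors of $K(u)$ with eigenvalue at most $3\varepsilon n$. Its range contains the ground state, because $\bra{\hat0^n}K(u)\ket{\hat0^n}=0$. The next lemma shows that this entire subspace avoids the cut. It uses exponential weights in the manner of Agmon~\cite{agmon}.

\begin{lemma}\label{lem:barrier}
For $0\leq u\leq u_*$ we have $\|Q\,\Pi_u\|\leq4nq$.
\end{lemma}
\begin{proof}
Write $K=K(u)$ and $\Pi=\Pi_u$, and define the diagonal operators
\[
\omega(z):=\theta\max\big\{0,\ \varepsilon n-|V(z)+(\eta+\varepsilon)n|\big\},\qquad D:=\E^{\omega}-1 .
\]
The function $D$ vanishes unless $-(\eta+2\varepsilon)n<V(z)<-\eta n$. By Lemma~\ref{lem:steep}, a unit vector $\phi$ supported in that range has
\begin{equation}\label{eq:shell}
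\bra{\phi}K\ket{\phi}\geq\big((1-u)R\delta-u(\eta+2\varepsilon)\big)n
\geq u_*(\Gamma\delta-\eta-2\varepsilon)n\geq4\varepsilon n .
\end{equation}
Let $\sigma:=\|D\Pi\|$, and take a real unit vector $v$ in the range of $\Pi$ with $\Pi D^2\Pi v=\sigma^2v$. Since $Kv$ also lies in that range, $\bra{v}D^2K\ket{v}=\sigma^2\bra{v}K\ket{v}\leq3\varepsilon n\sigma^2$. On the other hand, Equation~\ref{eq:shell} gives $\bra{v}DKD\ket{v}\geq4\varepsilon n\sigma^2$. The off-diagonal entries of $K$ join neighbors and have size at most $R/2$, so
\begin{align*}
\varepsilon n\sigma^2&\leq\bra{v}\big(DKD-\tfrac12D^2K-\tfrac12KD^2\big)\ket{v}
=-\frac12\sum_{z,z'}K_{zz'}\big(D(z)-D(z')\big)^2v(z)v(z')\\
&\leq\frac R4\sum_i\sum_z\big(D(z)-D(z^i)\big)^2\,|v(z)v(z^i)| .
\end{align*}
As $|\omega(z)-\omega(z^i)|\leq\theta d_i$, we have
\[
\big(D(z)-D(z^i)\big)^2=2\E^{\omega(z)+\omega(z^i)}\big(\cosh(\omega(z)-\omega(z^i))-1\big)
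\leq2\E^{\omega(z)+\omega(z^i)}(\E^{\theta d_i}-1).
\]
Moreover, by Equation~\ref{eq:deg},
\begin{equation}\label{eq:expdeg}
\sum_i(\E^{\theta d_i}-1)\leq nL\sum_{r\geq1}(\theta L)^r\leq2\theta L^2n=\frac{\varepsilon n}{2R^2}.
\end{equation}
The Cauchy--Schwarz inequality in $z$ now yields $\varepsilon n\sigma^2\leq\frac14\varepsilon n\|\E^\omega v\|^2\leq\frac14\varepsilon n(\sigma+1)^2$. Hence $\sigma\leq1$, and $\|\E^\omega\Pi\|\leq2$.

If $z$ and $z^i$ lie on opposite sides of the cut, then $|V(z)+(\eta+\varepsilon)n|\leq d_i$. Equation~\ref{eq:expdeg} gives $\E^{\theta d_i}\leq2n$, so that $\E^{-\omega(z)}\leq2nq$. Therefore $\|Q\Pi\|\leq\|Q\E^{-\omega}\|\,\|\E^\omega\Pi\|\leq4nq$.
\end{proof}

\subsection{The Running Time}
We prove part (a). Let $t_*\in[0,T]$ separate the stages with $s\leq s_*$ from those with $s>s_*$. Either group may be empty.

First, the initial state has little weight beyond the cut. By Lemma~\ref{lem:field}, Equation~\ref{eq:sweep} applies with $A=RH_0$, $B=-V$, $w=\varepsilon$, $u=1$ and no stages. It gives $\bra{\hat0^n}\E^{-\theta V}\ket{\hat0^n}\leq\E^{2\theta\varepsilon n}$, and Markov's inequality then gives
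\begin{equation}\label{eq:initial}
\|P\ket{\hat0^n}\|^2\leq\E^{-\theta(\eta-\varepsilon)n}\leq q .
\end{equation}

Second, little weight crosses the cut before $t_*$. Consider a time $t<t_*$, and let $u=u(s(t))$. By Lemma~\ref{lem:field}, Equation~\ref{eq:sweep} also applies with $A=RH_0$, $B=V$ and $w=\varepsilon$. It gives $\bra{\psi(t)}\E^{\theta K(u)}\ket{\psi(t)}\leq\E^{2\theta\varepsilon n}$, so that $\|(1-\Pi_u)\psi(t)\|^2\leq q$. With Lemma~\ref{lem:barrier} we get $\|Q\psi(t)\|\leq4nq+\sqrt q\leq5n\sqrt q$. By Equation~\ref{eq:comm}, within each stage
\[
\frac{d}{dt}\|P\psi(t)\|^2=\mathrm{i}\bra{\psi(t)}[H(s(t)),P]\ket{\psi(t)}
\leq\frac n2\|Q\psi(t)\|^2\leq13n^3q .
\]
Consequently $\|P\psi(t_*)\|^2\leq(1+13n^3T)q$.

Third, the rest of the state cannot descend far after $t_*$. Lemma~\ref{lem:mono} with $A=-V$, $B=-V-\Gamma H_0$ and $w=0$ shows that $\E^{-\theta(V+\Gamma H_0)}\leq\E^{\theta\varepsilon n}\E^{-\theta V}$. Hence
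\begin{equation}\label{eq:well}
(1-P)\,\E^{-\theta(V+\Gamma H_0)}\,(1-P)\leq\E^{\theta(\eta+2\varepsilon)n}.
\end{equation}
Let $\chi:=(1-P)\psi(t_*)$ evolve to $\chi'$ under the remaining stages. Now take $A=-V-\Gamma H_0$, $B=-V$ and $w=\Gamma$. For $s>s_*$, the Hamiltonian $H(s)$ commutes with $A_u=-V-(1-u)\Gamma H_0$ when $(1-u)\Gamma=(1-s)/s$. This $u$ lies in $[0,1]$ and increases with $s$. Equations~\ref{eq:sweep} and~\ref{eq:well} therefore give
\[
\bra{\chi'}\E^{-\theta V}\ket{\chi'}\leq\E^{\theta(\Gamma+\varepsilon)n}\,\E^{\theta(\eta+2\varepsilon)n}\leq q\,\E^{\theta\Delta n}.
\]
So $\chi'$ has weight at most $q$ on the strings with $V(z)\leq-\Delta n$.

Finally, $\|\psi(T)-\chi'\|=\|P\psi(t_*)\|$ by unitarity. The probability of an output with $V(z)\leq-\Delta n$ is thus at most
\[
2q+2(1+13n^3T)q=(4+26n^3T)\,\E^{-\theta\varepsilon n}.
\]
This proves (a), with $c=\theta\varepsilon/2$ and $n_0$ large enough.

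\subsection{The Gap}
For part (b) we show that the ground state must cross the cut, and then apply a bottleneck bound of the kind studied in~\cite{cb}. For $s<1$, the Perron--Frobenius theorem shows that $H(s)$ has a unique ground state $\phi_s$. Hence $\|P\phi_s\|^2$ is continuous on $[0,s_*]$. At $s=0$ it is at most $q$, by Equation~\ref{eq:initial}.

At $s_*$, the vector $\phi_{s_*}$ is the ground state of $V+\Gamma H_0$. Using a minimizer of $f$ as a trial state, we see that its eigenvalue $E$ satisfies $E\leq-\Delta n+\Gamma n/2\leq-(\eta+4\varepsilon)n$. Since $\E^{-\theta E}\ketbra{\phi_{s_*}}{\phi_{s_*}}\leq\E^{-\theta(V+\Gamma H_0)}$, Equation~\ref{eq:well} implies $\|(1-P)\phi_{s_*}\|^2\leq q^2$.

For large $n$ there is thus an $s\leq s_*$ with $\|P\phi_s\|^2=\frac12$. Put $J:=2P-1$. Then $J\phi_s$ is a unit vector orthogonal to $\phi_s$, and by Equation~\ref{eq:comm} and Lemma~\ref{lem:barrier},
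\[
g(s)\leq\bra{\phi_s}\big(JH(s)J-H(s)\big)\ket{\phi_s}
=2\bra{\phi_s}J[H(s),P]\ket{\phi_s}\leq n\|Q\phi_s\|^2\leq16n^3q^2 .
\]
This completes the proof of Theorem~\ref{thm:general}.

\subsection{Generalization}\label{sec:general}
One proposed remedy for small gaps is to give each qubit its own field strength~\cite{paths}. Fix $0<\zeta\leq1$, and replace $H_0$ by $H_0'=\sum_i\zeta_iN_i$, where the $\zeta_i\in[\zeta,1]$ may depend on $f$. Then $\zeta H_0\leq H_0'\leq H_0$. So Lemma~\ref{lem:field} holds for $H_0'$ once $R\geq L^3/(2\varepsilon\zeta)$, and Lemma~\ref{lem:steep} holds with $\zeta\delta$ in place of $\delta$. The other steps use only $0<\zeta_i\leq1$. Theorem~\ref{thm:general} therefore holds for all these initial Hamiltonians, provided that $\Delta>\eta(1+1/(\zeta\delta))$.

\section{Lower Bounds for Satisfiability}
For a formula $\Phi$ with $m$ clauses, the function to be minimized is the number $F_\Phi(z)$ of clauses that $z$ violates. If every clause has $k$ distinct variables, then $\bar F_\Phi=2^{-k}m$.

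\subsection{The Random $k$-SAT Problem}
Fix $k\geq3$ and $\nu\geq1600$. Let $\Phi$ consist of $m=\lfloor\nu2^kn/k\rfloor$ independent clauses, each with $k$ distinct uniformly chosen variables and independent uniform signs. We write $\mu:=\nu/k$, so that $\mu n-1\leq\bar F_\Phi\leq\mu n$. `With high probability' means with probability tending to $1$ as $n\to\infty$.

\begin{lemma}\label{lem:sparse}
There is an $L=L(k,\nu)$ such that $F_\Phi$ is $L$-sparse with high probability.
\end{lemma}
The proof is a moment calculation, which is given in the appendix. Steepness comes from the clauses with exactly one true literal, which also underlie the analysis of frozen variables in~\cite{art}.

\begin{lemma}\label{lem:satsteep}
Define $y>0$ by $\sqrt y=\sqrt\mu-3.2/\sqrt k$. With high probability, $F_\Phi$ is $(\mu-y,\frac1{10})$-steep.
\end{lemma}
\begin{proof}
If it is not, then there are a string $z$ with $F_\Phi(z)\leq yn$ and a set $S$ of $\lceil n/10\rceil$ variables such that $F_\Phi(z^i)\leq F_\Phi(z)$ for all $i\in S$. Call such a pair $(z,S)$ bad. We bound the probability that a fixed pair is bad.

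Let $Z$ count the clauses that have exactly one true literal under $z$, with the variable of that literal in $S$. Let $M$ count the occurrences of variables of $S$ in the clauses that $z$ violates. Then $\sum_{i\in S}(F_\Phi(z^i)-F_\Phi(z))=Z-M$, so a bad pair has $M\geq Z$. Put
\[
p:=\frac{|S|}{n},\qquad\rho:=\sqrt{\mu/y}>1,\qquad\lambda:=(1+p(\rho-1))^k,\qquad
Y:=\rho^{M-Z}\lambda^{-F_\Phi(z)} .
\]
For a bad pair, $Y\geq\lambda^{-yn}\geq\E^{-pk(\rho-1)yn}$.

The variable $Y$ is a product of $m$ independent factors, one for each clause. With probability $pk2^{-k}$ a clause is counted by $Z$, and its factor is $1/\rho$. A violated clause with $j$ variables in $S$ has the factor $\rho^j/\lambda$. Violation is independent of the choice of variables, and any $\ell$ given positions of a clause all fall in $S$ with probability at most $p^\ell$. So, given violation, $\Ex[\rho^j]\leq\sum_\ell\binom k\ell(\rho-1)^\ell p^\ell=\lambda$. All other clauses have the factor $1$. It follows that
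\[
\Ex[Y]\leq\big(1-pk2^{-k}(1-1/\rho)\big)^m\leq\E^{\,k-pk(1-1/\rho)\mu n}.
\]
We have $\mu(1-1/\rho)-y(\rho-1)=(\sqrt\mu-\sqrt y)^2=10.24/k$. By Markov's inequality, the pair is bad with probability at most $\E^{k-10.24pn}\leq\E^{k-1.024n}$. The number of pairs is $2^n\binom n{\lceil n/10\rceil}$, which is at most $\E^{1.019n}$ for large $n$, because $\ln2+0.1\ln10+0.9\ln\frac{10}9<1.0183$. The union bound finishes the proof.
\end{proof}

We can now apply Theorem~\ref{thm:general}. For $\kappa=\frac1{10}$ we have $\delta=\frac15$, while $\eta=\mu-y<6.4\sqrt{\mu/k}=6.4\,\mu/\sqrt\nu$. Hence $\Delta:=38.5\,\mu/\sqrt\nu$ exceeds $\eta(1+1/\delta)=6\eta$. For large $n$ we also have $0<(1-39/\sqrt\nu)\bar F_\Phi\leq\bar F_\Phi-\Delta n$. This proves our main result.

\begin{theorem}\label{thm:sat}
For every $k\geq3$ and $\nu\geq1600$ there are $c>0$ and $s_*<1$ such that, with high probability, a random $k$-SAT formula $\Phi$ with $m=\lfloor\nu2^kn/k\rfloor$ clauses has the following properties. Simultaneously for all $T$ and all schedules of duration $T$, the output $z$ obeys
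\[
\Pr\Big[F_\Phi(z)\leq\Big(1-\frac{39}{\sqrt\nu}\Big)\frac m{2^k}\Big]\leq(1+T)\,\E^{-cn}.
\]
In particular, this bounds the probability of finding a satisfying assignment. If $\Phi$ is satisfiable, then also $g(s)\leq\E^{-cn}$ for some $s\leq s_*$.
\end{theorem}

The bound is linear in $1+T$, so many short runs do no better than one long run. By Section~\ref{sec:general}, the theorem also holds for field strengths in $[\zeta,1]$, with $1600/\zeta^2$ and $39/\zeta$ in place of $1600$ and $39$.

Random formulas are satisfiable with high probability up to density $2^k\ln2-O(k)$~\cite{ap}, that is, up to $\nu\approx k\ln2$. Coja-Oghlan~\cite[Theorem 1.1]{fix} gives a polynomial-time algorithm and a sequence $\epsilon_k\to0$ such that the algorithm finds a solution with high probability whenever $m/n\leq(1-\epsilon_k)2^k\ln k/k$. (His model allows a variable to repeat within a clause. The probability of no repetition stays bounded away from zero as $n\to\infty$, so his result carries over to our model.) Consequently, for all large $k$ and
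\[
1600\leq\nu\leq(1-\epsilon_k)\ln k ,
\]
random $k$-SAT is solved classically in polynomial time, while the adiabatic algorithm needs time $\E^{\Omega(n)}$.

\subsection{Approximating the 3SAT Problem}
Theorem~\ref{thm:general} also has content for clauses of size three. The formulas below are a sparse version of the three-spin ferromagnet of~\cite{bs}. They encode linear equations, so Gaussian elimination solves them.

\begin{theorem}\label{thm:3sat}
For every $0<\gamma\leq\frac18$ there are $c>0$ and an explicit infinite family of satisfiable 3CNF formulas, with a bounded number of occurrences per variable, for which the following holds. Every schedule of duration $T$ outputs an assignment that satisfies at least $(\frac78+\gamma)m$ clauses with probability at most $(1+T)\E^{-cn}$. Furthermore, $\min_sg(s)\leq\E^{-cn}$.
\end{theorem}
\begin{proof}
Let $b:=\gamma/5$. For arbitrarily large $d$, there are explicit infinite families of simple $d$-regular graphs whose normalized adjacency matrix $G$ has norm at most $2/\sqrt d$ on the vectors of mean zero~\cite{lps}. Fix such a $d$ with $\beta:=4/\sqrt d+2/d\leq b^3/4$, and take a graph of the family on $n$ vertices, with $n$ large. For each path $i,j,l$ on three distinct vertices, include the four clauses that express $z_i\oplus z_j\oplus z_l=0$. The string $0^n$ satisfies this formula, and $m=2d(d-1)n$.

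Each variable occurs in at most $d'$ clauses, for a constant $d'$. Any $r$ terms cover at most $3r$ variables, so $C_r\leq3r(d'+1)C_{r-1}$, while $C_0=n+m\leq(d'+1)n$. Hence $F_\Phi$ is $3(d'+1)$-sparse.

For $x,x',x''\in[-1,1]^n$, let $\Lambda(x,x',x'')$ be the average of $x_ix'_jx''_l$ over all paths, taken in both directions. With a bar denoting the mean of a vector, we claim that
\begin{equation}\label{eq:mix}
|\Lambda(x,x',x'')-\bar x\,\bar x'\,\bar x''|\leq\beta .
\end{equation}
Indeed, if $i$ and $l$ are independent neighbors of a uniform vertex $j$, then the average is $\frac1n\sum_jx'_j(Gx)_j(Gx'')_j$. Replacing $Gx$ by $\bar x$, and then $Gx''$ by $\bar x''$, changes it by at most $2/\sqrt d$ each time. Conditioning on $i\neq l$ changes it by at most $2/d$.

Now put $x_i:=(-1)^{z_i}$. A violated equation violates exactly one of its clauses, so $V(z)=-\frac m8\Lambda(x,x,x)$. Let $\eta:=b^3m/(4n)$, and suppose that $V(z)\leq-\eta n$. Then $\Lambda(x,x,x)\geq2b^3$, and Equation~\ref{eq:mix} gives $\bar x\geq b$. So at most $(1-b)n/2$ indices have $x_i=-1$. Let $e$ be the indicator vector of the indices with $x_i=1$ and $F_\Phi(z^i)\leq F_\Phi(z)$. Summing over these indices,
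\[
0\geq\sum_ie_i\big(V(z^i)-V(z)\big)
=\frac m4\big(\Lambda(e,x,x)+\Lambda(x,e,x)+\Lambda(x,x,e)\big)
\geq\frac{3m}4(\bar e\,b^2-\beta).
\]
Hence $\bar e\leq b/4$, and $F_\Phi$ is $(\eta,\frac12-\frac b4)$-steep. For this value of $\kappa$ we have $\delta=\frac12-\sqrt{1/4-b^2/16}\geq b^2/16$, so
\[
\eta(1+1/\delta)\leq(b^3/4+4b)\,m/n<\gamma m/n .
\]
Both parts of Theorem~\ref{thm:general} now apply with $\Delta=\gamma m/n$, since $\min F_\Phi=0\leq m/8-\gamma m$.
\end{proof}

\section{Conclusions}
The exponential slowdown that van Dam, Mosca and Vazirani found for a constructed function also occurs for typical $k$-SAT formulas when $k$ is large. No monotone schedule avoids it, it affects approximate as well as exact solutions, and it begins at densities where a classical algorithm still succeeds.

We have not optimized the constants. The rate $c$ is very small, and Theorem~\ref{thm:sat} reaches satisfiable formulas only when $k$ exceeds roughly $2300$. The comparison with the classical algorithm is asymptotic in $k$, and random 3SAT remains open. Our proof also does not cover paths with additional intermediate Hamiltonians, or schedules that move back and forth. It would be interesting to know whether either of these can carry the algorithm from density $2^k/k$ up to $2^k\ln k/k$.

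\appendix
\section{Proof that Random Formulas are Sparse}
\setcounter{lemma}{4}
\begin{lemma}
There is an $L=L(k,\nu)$ such that $F_\Phi$ is $L$-sparse with high probability.
\end{lemma}
\begin{proof}
Let $\alpha:=\nu2^k/k\geq m/n$ and $L_0:=k+1+\alpha k^2$. We identify the terms by their labels, so that $C_r$ is a sum of indicators, one for each sequence of $r+1$ labels.

For $r\geq1$, fix the labels $h_0,\dots,h_{r-1}$ and condition on the clauses among them. Their supports cover a set $U$ of at most $rk$ variables. At most $rk$ of the terms $N_i$ meet $U$, and at most $r$ clauses have been exposed. Every other clause meets $U$ with probability at most $k\cdot rk/n$. The expected number of ways to extend a chain is therefore at most $rL_0$. Since $C_0=n+m\leq nL_0$, induction gives
\[
\Ex[C_r]\leq n\,r!\,L_0^{r+1}\qquad\text{for all } r\geq0 .
\]

Two sequences with no clause label in common have independent indicators. If two chains of length $r$ do share a clause, then the supports of their $2r+2$ entries have a connected intersection graph, so these entries can be reordered into one chain. Hence
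\[
\mathrm{Var}[C_r]\leq(2r+2)!\;\Ex[C_{2r+1}],
\]
which is $O(n)$ for each fixed $r$.

Take $L:=2L_0$, and let $\pi_r(n)$ be the probability that $C_r>n\,r!\,L^{r+1}$. Markov's inequality gives $\pi_r(n)\leq2^{-r-1}$ for all $n$. The threshold exceeds the mean by at least $n$, so Chebyshev's inequality gives $\pi_r(n)\to0$ for each fixed $r$. By dominated convergence, $\sum_r\pi_r(n)\to0$.
\end{proof}

\end{document}
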